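\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kb}{\overline{k}}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}

\begin{document}

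\title{The uniform open image theorem beyond $\ell$-adic Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cadoret and Tamagawa proved that a geometrically Lie perfect $\ell$-adic representation of the fundamental group of a curve over a number field has image of bounded index at all but finitely many points of bounded degree. We treat representations into arbitrary finitely generated virtually pro-$\ell$ groups, and show that the only obstructions to such a bound come from post-critically finite sequences of rational maps. We deduce that the uniform open image theorem holds with coefficients in any local field and, for $\ell\geq5$, in any complete Noetherian local ring with finite residue field of characteristic $\ell$.
\end{abstract}

\maketitle

{\small\noindent\textbf{Keywords}: Galois representations, open image theorem, gonality, post-critically finite maps, linear pro-$\ell$ groups}

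\section{Introduction}

Let $X$ be a smooth, geometrically connected curve over a number field $k$, and let
\[
\rho:\pi_1(X)\to G
\]
be a continuous surjection onto a profinite group. Fix a prime $\ell$. We call $\rho$ \emph{admissible} if $G$ is topologically finitely generated and has an open pro-$\ell$ subgroup. We write $\Gamma=\rho(\pi_1(X_{\kb}))$ for the geometric monodromy group, and $\KK(\rho)$ for the corresponding Galois extension of $\kb(X)$.

A closed point $x$ of $X$ gives a specialization $\Gal(\kb/k(x))\to G$, whose image $G_x$ is well defined up to conjugacy. We say that $\rho$ is \emph{uniform} if for every $d$ there is a constant $B$ such that $[G:G_x]\leq B$ for all but finitely many $x$ with $[k(x):k]\leq d$. The uniform open image theorem of Cadoret and Tamagawa \cite{CT1,CT2} says that $\rho$ is uniform if $G\subseteq\GL_n(\Zl)$ and $\Gamma$ is \emph{Lie perfect}, meaning that all its open subgroups have finite abelianization. It has been extended to rational points in positive characteristic \cite{Amb}, and its application to torsion points has been given a new proof \cite{JSX}.

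These results concern $\ell$-adic Lie groups. They do not cover representations over $\Fl[[T]]$, over Iwasawa algebras or over deformation rings, and for general admissible $\rho$ uniformity can fail. For instance, let $\rho$ describe the tree of iterated preimages of a variable point under a post-critically finite quadratic map $f$. At the points $x=f^n(y)$ with $y$ rational, the index of $G_x$ is at least $2^n$. Our first result says that all failures are of this kind, provided that the map is allowed to vary within a finite set.

\begin{definition}
A sequence $(f_n)_{n\geq1}$ in $\kb(z)$ of rational maps of degree at least $2$ is \textbf{post-critically finite} if there are finite sets $P_n\subset\mathbb{P}^1(\kb)$ such that $P_{n-1}$ contains $f_n(P_n)$ and the critical values of $f_n$, and only finitely many distinct maps $f_n$ and sets $P_n$ occur. A \textbf{backward orbit} of the sequence in an extension $\KK$ of $\kb$ is a sequence $t_n\in\KK\setminus\kb$ with $f_n(t_n)=t_{n-1}$.
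\end{definition}

\begin{theorem}\label{thm:criterion}
Let $\rho$ be admissible.
\begin{enumerate}
\item[(i)] If $\rho$ is not uniform, then $\KK(\rho)$ contains a backward orbit of a post-critically finite sequence.
\item[(ii)] Conversely, suppose that $\KK(\rho)$ contains such an orbit, and that each specialization of $\rho$ ramifies at only finitely many places. Then some finite \'etale cover of $X$, defined over a finite extension of $k$, carries an admissible $\rho'$ which is not uniform and satisfies $\KK(\rho')=\KK(\rho)$.
\end{enumerate}
\end{theorem}

By a \emph{coefficient ring} we mean a complete Noetherian local ring with finite residue field of characteristic $\ell$. For groups that are linear over such rings, the hypothesis of Cadoret and Tamagawa turns out to be enough:

\begin{theorem}\label{thm:linear}
Let $\rho$ be admissible, and let $R$ be a coefficient ring with $\dim R\leq1$ or $\ell\geq5$. If $\Gamma$ is Lie perfect and isomorphic to a closed subgroup of $\GL_n(R)$, then $\rho$ is uniform.
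\end{theorem}

\begin{remark}
Only $\Gamma$ has to be linear, so Galois may act nontrivially on the coefficients. We do not treat the case where $\ell\leq3$ and $\dim R\geq2$. As in \cite{CT2}, the proofs rely on a theorem of Faltings and are not effective.
\end{remark}

Applying theorem \ref{thm:linear} to a universal deformation, we obtain a single exceptional set and a single bound for all the lifts of a residual representation.

\begin{corollary}\label{cor:lifts}
Let $\ell\geq7$ and $k_\infty=k(\mu_{\ell^\infty})$, and let $\bar\rho:\pi_1(X)\to\GL_2(\Fl)$ have geometric image $\SL_2(\Fl)$. For every $d$ there are a finite set $Z\subset X(\kb)$ and a constant $B$ with the following property. Let $k'/k_\infty$ be finite, let $R$ be a coefficient ring with residue field $\Fl$, and let $r:\pi_1(X_{k'})\to\SL_2(R)$ be a continuous representation that lifts $\bar\rho$ on $\pi_1(X_{\kb})$. If $x\in X(\kb)\setminus Z$ has degree at most $d$ over $k$, then $r(\Gal(\kb/k'(x)))$ contains a subgroup of index at most $B[k':k_\infty]$ of $r(\pi_1(X_{\kb}))$.
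\end{corollary}

\begin{remark}
One such lift is Rohrlich's deformation of the Tate module over the $j$-line \cite{Roh1}, with values in $\SL_2(\Zl[[T]])$. Sufficient conditions for its specializations to be surjective are given in \cite{Roh2}. The corollary shows that they have bounded index for all but finitely many $j$-invariants of bounded degree.
\end{remark}

The proof begins like that of \cite{CT2}: a failure of uniformity gives a tower of curves of bounded gonality, which is pulled back from a tower of curves of genus at most one. Cadoret and Tamagawa exclude the latter by counting orbits on $\ell$-adic analytic homogeneous spaces. In our setting such towers do exist, and we use their arithmetic to describe them. The branch points have bounded degree and good reduction, so the unit equation leaves only finitely many configurations. This gives theorem \ref{thm:criterion}.

The same finiteness shows that, unless an open subgroup of the monodromy group has an infinite abelian quotient, there are subquotients which split into products again and again. Profinite groups in which no such splitting occurs will be called \emph{scattered} (definition \ref{def:scattered}). We obtain the following criterion, valid for every $\ell$:

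\begin{theorem}\label{thm:scattered}
If $\rho$ is admissible and $\Gamma$ is Lie perfect and scattered, then $\rho$ is uniform.
\end{theorem}

It remains to see that linear groups are scattered. For this we recover congruence subgroups from first-order terms in a Lie algebra, and argue by induction on the Krull dimension. In dimension one the required structure theory is due to Pink \cite{Pin}; for two-dimensional representations over larger rings, related results are proved in \cite{Bel,CLM}.

Sections \ref{sec:towers} and \ref{sec:pcf} contain the geometry and arithmetic of towers, and sections \ref{sec:genuszero} and \ref{sec:linear} the group theory. The results above are deduced in section \ref{sec:final}. Subgroups of profinite groups, including commutator subgroups, are always closed, and generation is meant topologically.

\section{Preliminaries on towers of curves}\label{sec:towers}

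We use two known facts. The first is Frey's consequence of Faltings' theorem \cite{Fre}: a curve over a number field with infinitely many points of degree at most $d$ has geometric gonality at most $2d$. The second is Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti}: a function field over $\kb$ that is generated by subfields of indices $a,b$ and genera $g_1,g_2$ has genus at most $ag_1+bg_2+(a-1)(b-1)$.

\begin{definition}
A \textbf{tower} over $k$ is a sequence $(B_n)_{n\geq0}$ of smooth projective geometrically connected curves over $k$, with Galois covers $\pi_n:B_n\to B_{n-1}$ of degree $\ell$ over $k$, such that all the maps $B_n\to B_0$ are \'etale outside one finite set $T_0\subset B_0$. The tower \textbf{has genus $g$} if all the $B_n$ do.
\end{definition}

\noindent\textbf{Notation.} Let $\sigma_n$ generate the Galois group of $\pi_n$, and let $T_n\subset B_n$ be the preimage of $T_0$. We regard the groups $\Pi_n=\pi_1(B_n\setminus T_n)$ as a decreasing sequence of open subgroups of $\Pi_0$, and set $H=\bigcap\Pi_n$ and $\Omega_n=\Pi_n/H$. We denote by $\widehat M_n$ and $M_n$ the groups of permutations of $\Omega_n$ induced by $\Pi_n$ and by its geometric part. Both are transitive pro-$\ell$ groups. The group $M_n$ is finitely generated, and it is a quotient of an open subgroup of $M_0$.

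\smallskip

A geometric version of the next lemma is a key step in \cite{CT2}. The proof below also keeps track of the field of definition.

\begin{lemma}\label{lem:pullback}
Let $(Y_n)$ be a tower over $k$ of bounded geometric gonality. After discarding finitely many terms, there are a tower $(B_n)$ over $k$ of genus $0$ or $1$ and a finite map $Y_0\to B_0$ such that $Y_n$ is the normalization of $Y_0\times_{B_0}B_n$.
\end{lemma}

\begin{proof}
Set $F_n=\kb(Y_n)$. Let $e$ be the least integer such that, for some $g$, infinitely many $F_n$ have a subfield over $\kb$ of index $e$ and genus at most $g$. Fix such a $g$, and call these subfields distinguished. By minimality of $e$, after discarding finitely many terms no $F_n$ has a subfield of index less than $e$ and genus at most $2eg+e^2$.

By Castelnuovo's inequality, $F_n$ then has at most one distinguished subfield $E_n$. If it exists, it is therefore stable under $\sigma_n$ and under $\Gal(\kb/k)$. The automorphism $\sigma_n$ is nontrivial on $E_n$, since otherwise $E_n$ would have index $e/\ell$ in $F_{n-1}$. Its fixed field in $E_n$ is thus a distinguished subfield of $F_{n-1}$. Hence $E_n$ exists for every $n$, the extension $E_n/E_{n-1}$ is Galois of degree $\ell$, and $F_n=F_{n-1}E_n$.

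By Galois descent the $E_n$ come from curves $B_n$ and Galois covers over $k$. The maps $Y_n\to B_0$ are \'etale outside a fixed finite set, so the same is true of $B_n\to B_0$. The genus of $B_n$ is non-decreasing and bounded, so by the Riemann--Hurwitz formula it is eventually constant, equal to $0$ or $1$.
\end{proof}

\begin{proposition}\label{prop:tower}
Suppose that $\rho$ is admissible and not uniform. There is a tower $(B_n)$ of genus $0$ or $1$, over a finite extension of $k$, such that $\bigcup\kb(B_n)\subseteq\KK(\rho)$ and an open subgroup of $\Gamma$ surjects onto an open subgroup of $M_0$.
\end{proposition}

\begin{proof}
Choose distinct points $x_i$ of bounded degree with $[G:G_{x_i}]\to\infty$, and an open pro-$\ell$ subgroup $U_0$ of $G$. A finitely generated pro-$\ell$ group has finitely many maximal subgroups, all normal of index $\ell$. We can therefore construct $U_0\supset U_1\supset\cdots$, each normal of index $\ell$ in the previous one, and each containing $G_{x_i}\cap U_0$ for infinitely many $i$.

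There is then a $d$ such that each of the corresponding covers of $X$ has infinitely many points of degree at most $d$ over $k$. In particular their fields of constants have degree at most $d$, and so stabilize. From that point on the compactified covers form a tower $(Y_n)$, whose gonality is bounded by Frey's theorem. Apply lemma \ref{lem:pullback}.

The fields $\kb(B_n)$ and $\kb(Y_0)$ are linearly disjoint over $\kb(B_0)$. So every conjugate of $\kb(B_n)$ over $\kb(B_0)$ is a conjugate over $\kb(Y_0)$, and lies in $\KK(\rho)$. Restriction thus gives a homomorphism $\Gal(\KK(\rho)/\kb(Y_0))\to M_0$ with open image.
\end{proof}

\section{Recovering a post-critically finite sequence from a tower}\label{sec:pcf}

For a tower of genus $0$, let $S_n\subseteq T_n(\kb)$ be the set of all critical values of the maps $B_m\to B_n$ with $m>n$. Then $S_{n-1}$ is the union of $\pi_n(S_n)$ and the two critical values of $\pi_n$. Over $\mathbb{C}$ the size of $S_n$ could grow, but over a number field it cannot.

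\begin{proposition}\label{prop:pcf}
Let $(B_n)$ be a tower of genus $0$ or $1$ over a number field $k$. Then $\bigcup\kb(B_n)$ contains a backward orbit of a post-critically finite sequence. In genus $0$, the cardinality of $S_n$ is bounded.
\end{proposition}

\begin{proof}
Suppose first that the genus is $1$. Choose compatible origins in $B_n(\kb)$, so that the $\pi_n$ become isogenies. The Jacobians of the $B_n$ are isogenous over $k$, so by Shafarevich's theorem they fall into finitely many isomorphism classes. Fix a Weierstrass model of each class, and let $t_n$ be the resulting $x$-coordinate on $B_n$. There are finitely many isogenies of degree $\ell$ between these models, so $t_{n-1}=f_n(t_n)$ with $f_n$ in a finite set. For $P_n$ we take the image of the $2$-torsion.

Now let the genus be $0$. If some $S_n$ has two elements, then all the covers $B_m\to B_n$ are cyclic. From that point on $|S_m|=2$, and we may take $f_m=z^\ell$. We can therefore assume that $|S_n|\geq3$ for all $n$.

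Let $\Sigma$ be a finite set of places of $k$ containing those above $\ell$ and $\infty$. Let $k_\Sigma$ be the maximal extension of $k$ unramified outside $\Sigma$, and $\mathcal{O}$ its ring of $\Sigma$-integers. Call a finite subset of a projective line over $\kb$ \emph{good} if the cross-ratio of any four distinct points in it belongs to $\mathcal{O}^\times$. For a set containing $0,1,\infty$, this means that all the nonzero differences of its finite elements lie in $\mathcal{O}^\times$.

Choose $\Sigma$ so that $T_0(\kb)$ is good. We claim that every $T_n(\kb)$ is good. In suitable coordinates $\pi_n$ is $z\mapsto z^\ell$ and $T_{n-1}$ contains $0,1,\infty$. The points of $T_n$ other than $0,\infty$ are $\ell$-th roots of units, hence units of $\mathcal{O}$. If $u\neq v$ are two of them, then either $u-v$ divides the unit $u^\ell-v^\ell$, or $u-v=(1-\zeta_\ell)u$ for a primitive $\ell$-th root of unity $\zeta_\ell$. The claim follows by induction.

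Every point of $S_n$ is the image, under a map defined over $k$, of one of the two critical points of some $\pi_m$. It therefore has degree at most $2$ over $k$. A cross-ratio $\lambda$ of four points of $S_n$ thus has degree at most $16$ and lies in $k_\Sigma$. By Hermite's theorem, $\lambda$ belongs to a number field independent of $n$. Since $\lambda$ and $1-\lambda$ are both $\Sigma$-units, the theorem of Siegel and Mahler leaves finitely many possibilities for it.

Choose a coordinate $t_n$ on $B_{n,\kb}$ that sends three points of $S_n$ to $0,1,\infty$. All the sets $P_n=t_n(S_n)$ then lie in one finite set $P$. Write $t_{n-1}=f_n(t_n)$. For each pair of distinct points of $P$, fix a M\"obius transformation sending $0,\infty$ to them. Then $f_n=\alpha\circ z^\ell\circ\beta$, where $\alpha$ is one of these, and the M\"obius transformation $\beta$ sends $0,1,\infty$ into the finite set $(\alpha\circ z^\ell)^{-1}(P)$. Hence only finitely many $f_n$ occur.
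\end{proof}

\section{Group theory for towers of genus zero}\label{sec:genuszero}

\subsection{Scattered groups}
As in \cite{CRW}, a subgroup of a profinite group $\Gamma$ is \emph{locally normal} if its normalizer is open. For locally normal $A,A'$ we write $A\leq A'$ if $A\cap U\subseteq A'$ for some open subgroup $U$. In that case the group $(A'\cap U)/(A\cap U)$ is defined for all small open normal $U$, and shrinking $U$ replaces it by an open subgroup. We write $A\ll A'$ if it is not virtually solvable.

\begin{definition}\label{def:scattered}
A \textbf{dense chain} is a family $(A_r)$ of locally normal subgroups, indexed by an infinite densely ordered set, such that $A_r\ll A_s$ whenever $r<s$. A profinite group is \textbf{scattered} if it has no dense chain.
\end{definition}

Quotients of scattered groups are scattered, and a group is scattered if and only if an open subgroup is.

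\begin{lemma}\label{lem:devissage}
Let $N_1,\dots,N_h$ be normal subgroups of $\Gamma$ with virtually solvable intersection. If every $\Gamma/N_i$ is scattered, so is $\Gamma$.
\end{lemma}

\begin{proof}
Let $(A_r)$ be a dense chain. Its image in $\Gamma/N_1$ is not one, so the relation $\ll$ fails between the images of $A_r$ and $A_s$ for some $r<s$. Let $r\leq t<t'\leq s$, and let $A,A'$ be the intersections of $A_t,A_{t'}$ with a small open normal subgroup. In the exact sequence
\[
1\to(A'\cap N_1)/(A\cap N_1)\to A'/A\to A'N_1/AN_1\to1
\]
the last term is virtually solvable and the middle one is not, so the first is not. Thus $(A_t\cap N_1)_{r\leq t\leq s}$ is a dense chain. Repeating the argument with $N_2,\dots,N_h$ gives a dense chain inside a virtually solvable group, which is absurd.
\end{proof}

\subsection{The monodromy group of a tower}
The following result combines the orbifold Euler characteristic, familiar from complex dynamics, with a commutator argument from the theory of branch groups (cf.~\cite{Gri}).

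\begin{proposition}\label{prop:dichotomy}
For a tower of genus $0$ over a number field, $M_0$ cannot be both Lie perfect and scattered.
\end{proposition}

We first reduce to the case where
\begin{equation}\label{eq:maximal}
\text{every subgroup of $\Pi_0$ that strictly contains $H$ is open.}
\end{equation}
Identify the subgroups containing $H$ with their images in $\widehat M_0$. As $M_0$ is transitive, each such $H'$ equals $H(H'\cap M_0)$. Let $(H_i)$ be a chain of these of infinite index, and let $W$ be the closure of $\bigcup(H_i\cap M_0)$. If $W$ were open in $M_0$, its Frattini subgroup would be open, and we would have $W=H_i\cap M_0$ for some $i$. So $HW$ has infinite index, and Zorn's lemma gives a maximal $H'\supseteq H$ of infinite index.

Since $\widehat M_0$ is pro-$\ell$, the group $H'$ is the intersection of a chain of open subgroups, each normal of index $\ell$ in the previous one. The corresponding curves are dominated by the $B_n$, so they form a tower of genus $0$. Its geometric monodromy group is a quotient of $M_0$. It is enough to treat this tower, so we assume \eqref{eq:maximal} for the rest of the section.

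\smallskip

\noindent\textbf{Notation.} The translates of $\Omega_n$ in $\Omega_0$ are the \emph{cells of level $n$}. For $q\in B_n(\kb)$, let $\nu_n(q)$ be the order of an inertia group at $q$ in $M_n$. It is a power of $\ell$ or $\infty$, and it exceeds $1$ exactly on $S_n$. We call $n\geq1$ \emph{symmetric} if $\nu_n\circ\sigma_n=\nu_n$. Finally, $\NN_n$ is the set of nontrivial subgroups of $M_n$ that are normal in $\widehat M_n$.

\smallskip

By \eqref{eq:maximal}, every $N\in\NN_n$ has open orbits on $\Omega_n$. For $m\geq n$, the stabilizer of $\Omega_m$ in $N$ therefore induces a group $N^{(m)}\in\NN_m$, which is transitive when $m$ is large.

\begin{lemma}\label{lem:euclid}
If all large $n$ are symmetric, then $M_0$ is not Lie perfect.
\end{lemma}

\begin{proof}
Let $p\in B_{n-1}(\kb)$. If $p$ is the image of a critical point $q$ of $\pi_n$, then $\nu_{n-1}(p)=\ell\nu_n(q)$. Otherwise inertia at $p$ preserves the $\ell$ cells of level $n$ in $\Omega_{n-1}$, and its orders on them are the $\nu_n(q)$ with $\pi_n(q)=p$. For symmetric $n$ these all equal $\nu_{n-1}(p)$. It follows that the numbers
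\[
\chi_n=2-\sum_{q\in S_n}\left(1-\frac1{\nu_n(q)}\right)
\]
satisfy $\chi_n=\ell\chi_{n-1}$ for large $n$. They are bounded by proposition \ref{prop:pcf}, so they eventually vanish. The fundamental group of a $2$-orbifold of Euler characteristic zero is virtually abelian. Hence the infinite group $M_n$ is virtually abelian for large $n$, and it is a quotient of an open subgroup of $M_0$.
\end{proof}

From now on we suppose that infinitely many $n$ are not symmetric.

\begin{lemma}\label{lem:prime}
If $N,N'\in\NN_n$, then $[N,N']\in\NN_n$. No member of $\NN_n$ is virtually solvable.
\end{lemma}

\begin{proof}
Suppose that $N$ and $N'$ commute, and choose $m$ such that $A=N^{(m)}$ and $N'^{(m)}$ are transitive. Then $A$ is a simply transitive normal subgroup of $M_m$. If $g\in M_m$ fixes a point $\omega$, its set of fixed points is the orbit of $\omega$ under the centralizer $C_A(g)$. This set is therefore either open or without interior.

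For each $p\in S_m$ choose a generator $g_p$ of inertia. An increasing sequence of open subgroups of $A$ stabilizes, so only finitely many open sets occur among the fixed sets of the $g_p^{\ell^i}$. Choose $m'\geq m$ such that they are all unions of cells of level $m'$.

Let $j>m'$, and let $q\in B_j(\kb)$ lie over $p\in S_m$ with ramification index $e$. Then $q$ corresponds to an orbit of $g_p$ consisting of $e$ cells of level $j$. The number $e\nu_j(q)$ is the least $\ell^i$ such that $g_p^{\ell^i}$ is the identity on these cells, or $\infty$ if there is none. By the choice of $m'$, it depends only on the image of $q$ in $B_{m'}$. As $e$ is the same for $q$ and $\sigma_jq$, every $j>m'$ is symmetric, a contradiction.

For the last statement, $N$ is infinite, so each of its open subgroups contains a member of $\NN_n$. The derived series of that member stays in $\NN_n$.
\end{proof}

\begin{lemma}\label{lem:split}
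Suppose that $m$ is not symmetric. Every $N\in\NN_{m-1}$ contains a locally normal subgroup $D$ of $M_{m-1}$ which is the identity outside $\Omega_m$ and whose restriction to $\Omega_m$ belongs to $\NN_m$.
\end{lemma}

\begin{proof}
Let $\tau\in M_{m-1}$ move $\Omega_m$, and set $C_i=\tau^i\Omega_m$ for $i\in\mathbb{Z}/\ell\mathbb{Z}$. These are the cells of level $m$ in $\Omega_{m-1}$. Let $K_i\subseteq M_{m-1}$ be the subgroup acting trivially on $C_i$. Since $\Pi_m$ is normal in $\Pi_{m-1}$, the group $K_i$ preserves every $C_j$ and is normalized by $\Pi_m$.

As $m$ is not symmetric, some generator of inertia $g$ preserves all the $C_j$ and does not have the same order on all of them. Let $i\neq0$. Since $i$ generates $\mathbb{Z}/\ell\mathbb{Z}$, there is a $j$ such that the order of $g$ on $C_{j+i}$ is less than its order on $C_j$. A power of $\tau^{-j}g\tau^j$ then lies in $K_i$ and is nontrivial on $C_0$. So the restriction of $K_i$ to $\Omega_m$ belongs to $\NN_m$.

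Let $N_0$ be the stabilizer of $\Omega_m$ in $N$, and take $D=[\cdots[[N_0,K_1],K_2],\dots,K_{\ell-1}]$. This group is normalized by $\Pi_m$, and it lies in $N$ and in every $K_i$ with $i\neq0$. Its restriction to $\Omega_m$ belongs to $\NN_m$ by lemma \ref{lem:prime}.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:dichotomy}]
In view of lemma \ref{lem:euclid}, it suffices to find a dense chain under our standing assumptions. For $N\in\NN_n$, let $\mathcal{L}(N)$ be the set of locally normal subgroups of $M_n$ contained in $N$. Its extreme elements satisfy $1\ll N$ by lemma \ref{lem:prime}.

Choose $m>n$ not symmetric, and apply lemma \ref{lem:split} to $N^{(m-1)}$. We obtain $D\times\tau D\tau^{-1}\subseteq N^{(m-1)}$, where restriction identifies $D$ with some $N'\in\NN_m$. For $A\in\mathcal{L}(N')$, viewed inside $D$, let $\alpha_0(A)$ and $\alpha_1(A)$ be the preimages of
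\[
A\times1\qquad\text{and}\qquad D\times\tau A\tau^{-1}
\]
in the stabilizer of $\Omega_{m-1}$ in $N$. The maps $\alpha_0,\alpha_1:\mathcal{L}(N')\to\mathcal{L}(N)$ preserve $\leq$ and $\ll$, and $\alpha_0(N')=\alpha_1(1)$.

Thus each $\mathcal{L}(N)$ contains two consecutive copies of another set of the same kind, meeting in a midpoint. Start from $N=M_0$ and bisect repeatedly. The midpoints are ordered like the dyadic rationals in $(0,1)$. Between any two of them lies a whole copy of some $\mathcal{L}(N')$, so they form a dense chain.
\end{proof}

\section{Group theory for $\GL_n(R)$}\label{sec:linear}

This section is devoted to the following statement.

\begin{theorem}\label{thm:linscat}
Let $R$ be a coefficient ring with $\dim R\leq1$ or $\ell\geq5$. Every finitely generated closed subgroup of $\GL_n(R)$ is scattered.
\end{theorem}

\noindent\textbf{Notation.} Let $R$ be a coefficient ring which is a domain, with maximal ideal $\m$ and fraction field $F$. By Nagata's theorem, its normalization in a finite extension of $F$ is finite over $R$, and is again a coefficient ring. A \emph{lattice} in an $F$-vector space is a finitely generated $R$-submodule that spans it. Lattices are compact for the $\m$-adic topology, and each contains a nonzero multiple of any other.

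A homomorphism from a profinite group $\Gamma$ to the $F$-points of an affine algebraic group is \emph{bounded} if each regular function maps $\Gamma$ continuously into a lattice of $F$. In that case $\Gamma$ acts continuously on a lattice in every representation of the algebraic group. The letter $\GG$ always denotes an absolutely simple adjoint group.

\subsection{Reduction to simple groups}

\begin{lemma}\label{lem:simple}
Let $\Gamma\to\GL(W)$ be bounded, with image that is not scattered. There are an open subgroup $\Gamma_1$ whose image has connected Zariski closure $\HH$, a finite extension $F'/F$, and a quotient $\GG'$ of $\HH_{F'}$, such that the image of $\Gamma_1$ in $\GG'(F')$ is not scattered.
\end{lemma}

\begin{proof}
Over a suitable $F'$, the group $\HH$ maps with solvable kernel onto a product of absolutely simple adjoint groups. Apply lemma \ref{lem:devissage}.
\end{proof}

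This image is Zariski dense, and it is bounded over the normalization of $R$ in $F'$.

\begin{lemma}\label{lem:quotient}
Let $\Gamma\subseteq\GG(F)$ be bounded, Zariski dense and not scattered. There is a normal subgroup $N\neq1$ such that $\Gamma/N$ is not scattered.
\end{lemma}

\begin{proof}
Nontrivial normal subgroups of open subgroups of $\Gamma$ are Zariski dense, so no two of them commute. Take a dense chain and indices $r<s<t$. The group $A_s$ is infinite. Intersect it with an open normal subgroup of $\Gamma$ that normalizes it, and let $N$ be the intersection of the finitely many conjugates of the result. Then $N$ contains their iterated commutator, so $N\neq1$. For $s\leq u\leq t$ the group $A_u$ contains an open subgroup of $N$, so the images of these groups in $\Gamma/N$ still form a dense chain.
\end{proof}

\subsection{Choosing the coefficient ring}
In this subsection and the next we assume $\ell\geq5$. Let $q:\widetilde\GG\to\GG$ be the simply connected cover, and let $V$ be the image of the map of Lie algebras $dq:\tilde\g\to\g$. Either $dq$ is an isomorphism, or it is a form of $\mathfrak{sl}_m\to\mathfrak{pgl}_m$ in characteristic $\ell$ with $\ell\mid m$. In both cases the following hold (cf.~\cite[\S1]{Pin}):
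\begin{itemize}
\item $V$ is absolutely irreducible, all the roots are among its weights, and $\GG\to\SL(V)$ is a closed immersion;
\item $\GG$ acts trivially on $\g/V$;
\item $\g$ has no nonzero invariants and $\tilde\g$ has no nonzero coinvariants.
\end{itemize}
Set $\delta=\dim V$. For a bounded $\Gamma\subseteq\GG(F)$, let $E$ be the image of $\Zl[[\Gamma]]$ in $\End(V)$, and let $Q_\gamma$ be the characteristic polynomial of $\gamma\in\Gamma$ on $V$. If $R$ is normal, $Q_\gamma$ has coefficients in $R$.

\begin{definition}
A bounded Zariski dense subgroup $\Gamma\subseteq\GG(F)$ is \textbf{tight} over $R$ if $R$ is normal, $E$ contains a lattice of $\End(V)$, and $R$ is finite over the closed subring generated by the coefficients of finitely many $Q_\gamma$.
\end{definition}

\begin{lemma}\label{lem:tight}
Let $R$ be normal, and let $\Gamma\subseteq\GG(F)$ be finitely generated, bounded and Zariski dense. There is a closed subring $R_1\subseteq R$, itself a coefficient ring, such that $\Gamma$ is tight over $R_1$ inside a model of $\GG$ over the fraction field of $R_1$.
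\end{lemma}

\begin{proof}
We use two standard tools from the theory of polynomial identities \cite{KKR}. Let $E_0$ be the $\Zl$-algebra generated by a finite set of generators of $\Gamma$. It is dense in $E$ and spans $\End(V)$ over $F$. By Shirshov's height theorem there are $w_1,\dots,w_h\in\Gamma$ such that $E_0$ is spanned by products of boundedly many powers of the $w_j$. Let $R_0\subseteq R$ be the closed subring generated by the coefficients of the polynomials $Q_{w_j}^\delta$. Being topologically finitely generated, it is a coefficient ring. The $R_0$-module $R_0E_0$ is finitely generated, hence compact, so it contains $E$.

Consider the Capelli polynomial
\[
C(x;y)=\sum_{\sigma}\operatorname{sgn}(\sigma)\,y_0x_{\sigma(1)}y_1\cdots x_{\sigma(\delta^2)}y_{\delta^2},
\]
which is not an identity of $\End(V)$. Its values on $E$ span a nonzero closed two-sided ideal $\mathfrak{c}$ of $E$. Since $C$ is alternating in $\delta^2$ variables, applying a linear operator $u$ of $\End(V)$ to all the $x_i$ multiplies its value by $\det u$. Following Razmyslov, take for $u$ left multiplication by $T-w_j$, whose determinant is $Q_{w_j}(T)^\delta$. Comparing coefficients of $T$ shows that $\mathfrak{c}$ is an $R_0$-module.

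Let $F_0$ be the fraction field of $R_0$. The finite-dimensional $F_0$-algebra $\mathcal{B}=F_0E$ spans $\End(V)$ over $F$, so it is prime, hence simple. Its centre $F_1$ is a finite extension of $F_0$ inside $F$, and $\mathcal{B}\otimes_{F_1}F=\End(V)$. Simplicity also gives $F_0\mathfrak{c}=\mathcal{B}$.

Let $R_1\subseteq R$ be the normalization of $R_0$ in $F_1$. Then $E$ both contains and is contained in an $R_1$-lattice of $\mathcal{B}$. The Zariski closure of $\Gamma$ in the unit group of $\mathcal{B}$ is a model of $\GG$ over $F_1$, and $\mathcal{B}$ is the endomorphism algebra of the corresponding model of $V$. So $\Gamma$ is tight over $R_1$.
\end{proof}

\subsection{Normal subgroups and congruence subgroups}
Let $\Gamma$ be tight over $R$. Set $\cA=RE$, and $\Gamma(b)=\Gamma\cap(1+b\cA)$ for $b\in\m$.

\begin{proposition}\label{prop:newton}
Every normal subgroup $N\neq1$ of $\Gamma$ contains $[\Gamma(b),\Gamma(b)]$ for some nonzero $b\in\m$.
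\end{proposition}

\begin{proof}
Fix a basis of $V$ and an embedding $\widetilde\GG\subseteq\SL_m$. For an ideal $J\subseteq\m$ put $K(J)=\widetilde\GG(F)\cap(1+M_m(J))$. Let $\widetilde N$ be the preimage of $N$ in $\widetilde\GG(F)$, and let $c:\GG\times\GG\to\widetilde\GG$ be the commutator morphism.

The \emph{level} of a subset $S\subseteq\Gamma$ is the $R$-module generated by the entries of the matrices $s-1$, for $s\in S$. In what follows ``fixed'' means depending only on $\Gamma$ and on the choices just made. We write $O(J)$ for an element of $J$ times a fixed lattice. An ideal is \emph{small} if it lies in $aR$, for a fixed nonzero $a\in\m$ which we shall replace by a multiple finitely many times. Let $I$ be a small ideal that is the level of some $S\subseteq N$.

\smallskip

\emph{Step 1. There is a fixed lattice $V_0\subseteq V$ such that, for every $Y\in IV_0$, the group $N$ contains an element $1+\ad Y+O(I^2)$.}

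A linear form on $\End(V)$ that vanishes on $\ad\g$ is the linear part at $1$ of a polynomial vanishing on $\GG$. So each $s\in S$ can be written $s=1+\ad X_s+O(I^2)$, with $X_s=O(I)$ in $\g$.

Fix a nonzero $e\in R$ with $eM_\delta(R)\subseteq E$. As $I$ is small, $\mathfrak{a}=e^{-1}I\cA$ is a two-sided ideal of $\cA$, and $S\subseteq1+\mathfrak{a}$. The map $n\mapsto n-1$ is a continuous $\Gamma$-equivariant homomorphism from $N\cap(1+\mathfrak{a})$ to $\mathfrak{a}/\mathfrak{a}^2$, so its image is a $\Zl[[\Gamma]]$-module. Hence $N$ contains an element $1+\ad Y+O(I^2)$ for every $Y$ in the $\Zl[[\Gamma]]$-span of the $X_s$.

Since $\g$ has no invariants, there are finitely many fixed $g_j\in\Gamma$ such that the maps $g_j-1:\g\to V$ have no common kernel. Let $I'$ be the $R$-module generated by the coordinates of all the $(g_j-1)X_s$. The span above contains $eI'R^\delta$. Moreover $e'I\subseteq I'+I^2$ for a fixed $e'\neq0$. As $I$ is small we have $I^2\subseteq\m e'I$, and Nakayama's lemma gives $e'I\subseteq I'$. We may take $V_0=ee'R^\delta$.

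\smallskip

\emph{Step 2. There is a fixed nonzero $f\in\m$ such that}
\begin{equation}\label{eq:approx}
K(fI)\subseteq\widetilde N\cdot K(f^{-1}I^2),
\end{equation}
\emph{and some subset of $N$ has a level $I_1$ with $fI\subseteq I_1\subseteq\m I$.}

For the second assertion, fix a nonzero $Y_0\in V_0$ such that $\ad Y_0$ has entries in $\m$, and let $e''$ be a nonzero entry. Let $I_1$ be the level of the set of elements attached by step 1 to the vectors of $IY_0$. As $I$ is small, the error terms have entries in $\m e''I$. So $I_1\subseteq\m I$, and $e''I\subseteq I_1$ by Nakayama's lemma.

For the first, let $\kappa(h):\g\to\tilde\g$ be the differential at $1$ of $c(h,\cdot)$, so that $\kappa(h)\circ dq=h-1$ on $\tilde\g$. Since $\tilde\g$ has no coinvariants, there are finitely many fixed $h_j\in\Gamma$ such that $\widetilde V_0=\sum\kappa(h_j)V_0$ is a lattice in $\tilde\g$. If $n_j\in N$ is attached to $Y_j\in IV_0$, Taylor expansion gives
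\[
\prod_jc(h_j,n_j)=1+\sum_j\kappa(h_j)Y_j+O(I^2),
\]
and this product lies in $\widetilde N$. On the other hand, for a suitable fixed $f$ every $y\in K(fI)$ has the form $1+Z+O(I^2)$ with $Z\in I\widetilde V_0$, as at the start of step 1. So there is $\tilde n\in\widetilde N$ with $\tilde n^{-1}y=1+O(I^2)$. Replacing $f$ by a multiple gives both assertions.

\smallskip

\emph{Step 3.} We may assume that small ideals lie in $f^3R$. Then $f^{-1}I^2\subseteq f^2I\subseteq fI_1$, and $I_1$ is again small. Iterating \eqref{eq:approx} yields $K(fI)\subseteq\widetilde N\cdot K(\m^j)$ for every $j$. Since $q$ is continuous on $K(\m)$ and $N$ is compact, we conclude that $K(fI)\subseteq\widetilde N$.

Finally, choose $b_0\neq0$ such that $\Gamma(b_0)$ has small level. If $\Gamma(b_0)=1$ we take $b=b_0$. Otherwise $\Gamma(b_0)$ and $N$ are both Zariski dense, so they do not commute, and the level $I$ of $N\cap\Gamma(b_0)$ is nonzero and small. As $c$ is polynomial and $c(1,1)=1$, it maps $\Gamma(b)\times\Gamma(b)$ into $K(fI)$ for a suitable $b\neq0$. Applying $q$ finishes the proof.
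\end{proof}

\subsection{Proof of theorem \ref{thm:linscat}}
Suppose the theorem fails. The kernel of reduction modulo the nilradical of $R$ is nilpotent, so by lemma \ref{lem:devissage} we may assume that $R$ is a domain. By lemma \ref{lem:simple} we may assume that $R$ is normal and that $\Gamma\subseteq\GG(F)$ is finitely generated, bounded, Zariski dense and not scattered.

\smallskip

\emph{The case $\dim R\leq1$.} Here $F$ is a local field, because $\Gamma$ is infinite. By \cite[Theorem 0.2]{Pin}, the group $[\Gamma,\Gamma]$ is a continuous image of a compact open subgroup of a simply connected, absolutely almost simple group over a local field. Every non-central normal subgroup of such a compact open subgroup is open \cite{Rie}. If $N\neq1$ is normal in $\Gamma$, then $[N,\Gamma]$ is infinite, hence open in $[\Gamma,\Gamma]$. So $\Gamma/N$ is virtually abelian, which contradicts lemma \ref{lem:quotient}.

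\smallskip

\emph{The case $\ell\geq5$.} By lemma \ref{lem:tight} there exist finitely generated tight groups that are not scattered. Choose one for which the rank $r$ of $\GG$ is minimal and, subject to this, $\dim R$ is minimal. By lemma \ref{lem:quotient}, proposition \ref{prop:newton} and lemma \ref{lem:devissage}, the group $\Gamma/\Gamma(b)$ is not scattered for some nonzero $b\in\m$.

For a prime $\p$ of $R$ with residue field $F_\p$, let $\Gamma$ act on $W_\p=\cA\otimes_RF_\p$ by left multiplication. The eigenvalues of $\gamma$ on $W_\p$ are exactly the roots of $Q_\gamma$ modulo $\p$. One inclusion is the Cayley--Hamilton theorem. For the other, let $u\in R_\p[T]$ be such that $u(\gamma)$ is invertible in $W_\p$. Then $u(\gamma)$ is invertible in $\cA_\p$, so its determinant on $V$ is a unit of $R_\p$, and $u$ is coprime to $Q_\gamma$ modulo $\p$.

It follows that the elements acting trivially on $W_\p$, for all the minimal primes $\p$ of $bR$, act unipotently on $\cA/b\cA$. This module has a finite $\Gamma$-stable filtration whose quotients are torsion-free over quotient domains of $R$: take the submodule killed by a maximal associated prime, and repeat. By Kolchin's theorem these elements have solvable image in $\Gamma/\Gamma(b)$. Lemma \ref{lem:devissage} thus gives a prime $\p\neq0$ such that the image of $\Gamma$ in $\GL(W_\p)$ is not scattered.

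Apply lemma \ref{lem:simple} to $W_\p$, obtaining $\Gamma_1$, $\HH$, $\GG'$ and a normal domain $R'$ finite over $R/\p$. By lemma \ref{lem:tight}, the image of $\Gamma_1$ in $\GG'$ is tight over some $R''\subseteq R'$.

We claim that $\HH$ has rank at most $r$. The eigenvalues of an element of $\Gamma$ on $V$ form a point of the diagonalizable subgroup of $\mathbb{G}_m^\delta$ defined by the relations between the weights of $V$. This subgroup is defined over $\mathbb{Z}$ and has relative dimension $r$. The relations persist modulo $\p$, so the characteristic polynomials of $\Gamma$ on $W_\p$ lie in a closed subvariety of dimension at most $r$. The same then holds for a maximal torus of $\HH$, which proves the claim.

By minimality of $r$, both $\HH$ and $\GG'$ have rank $r$. Every weight of $\HH$ on $W_\p$ therefore has a positive multiple which is a sum of roots of $\GG'$. The values of the roots at elements of $\Gamma_1$ are integral over $R''$, and every element of $\Gamma$ has a power in $\Gamma_1$. So the coefficients of all the $Q_\gamma$ modulo $\p$ are integral over $R''$.

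Finitely many such coefficients generate a finite, hence closed, $R''$-subalgebra of $R'$. As $\Gamma$ is tight, it follows that $R'$ is finite over $R''$. Thus $\dim R''=\dim R/\p<\dim R$, contrary to the choice of $\Gamma$. \qed

\section{The uniform open image theorem and some consequences}\label{sec:final}

\begin{proof}[Proof of theorems \ref{thm:scattered} and \ref{thm:linear}]
Suppose that $\Gamma$ is Lie perfect and scattered but $\rho$ is not uniform, and take the tower of proposition \ref{prop:tower}. Its group $M_0$ is then Lie perfect and scattered. In genus $1$ this is impossible because $M_0$ is infinite and abelian, and in genus $0$ it contradicts proposition \ref{prop:dichotomy}. This proves theorem \ref{thm:scattered}. Since $\pi_1(X_{\kb})$ is finitely generated, theorem \ref{thm:linear} follows by theorem \ref{thm:linscat}.
\end{proof}

To check admissibility below we use two facts. The automorphism group of a finitely generated virtually pro-$\ell$ group is virtually pro-$\ell$ \cite[Theorem 5.7]{DDMS}. Also, if $G$ is virtually pro-$\ell$ and one specialization of $\rho$ is finitely ramified, then $G$ is finitely generated: the image $G_x$ is finitely generated by Hermite's theorem, and $\Gamma G_x$ is open.

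\begin{proof}[Proof of theorem \ref{thm:criterion}]
Part (i) follows from propositions \ref{prop:tower} and \ref{prop:pcf}.

For (ii), let $(t_n)$ be the backward orbit and set $F_n=\kb(X)(t_n)$. The degrees $[F_n:\kb(t_n)]$ do not increase, so after discarding finitely many terms they all equal some $d$. Then $[F_n:F_0]=\deg(f_1\circ\cdots\circ f_n)$. Let $Y$ be the \'etale cover of $X_{\kb}$ with function field $F_0$. Enlarge $k$ so that $Y\to X$, the function $t_0$, all the $f_n$ and $P_n$, and a point $y\in Y$ with $t_0(y)\notin P_0$ are defined over $k$. The normalization $Y_n$ of $Y$ in $k(Y)(t_n)$ is a geometrically connected \'etale cover. Let $\rho'$ be the product of $\rho|_{\pi_1(Y)}$ with the action on the inverse limit $\Omega$ of the fibres of the $Y_n$. Then $\KK(\rho')=\KK(\rho)$.

The geometric monodromy group $M$ on $\Omega$ is transitive, finitely generated and virtually pro-$\ell$. By transitivity its centralizer is isomorphic to a subquotient of $M$. Since $\Aut(M)$ is virtually pro-$\ell$, so is the image $G'$ of $\rho'$.

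Outside a finite set of places, $t_0(y)$ does not meet $P_0$, and each $f_n$ has good reduction and is \'etale over the complement of $P_{n-1}$. At such a place, induction shows that the values of $t_n$ above $y$ are unramified and do not meet $P_n$; compare \cite{AHM}. So the specialization of $\rho'$ at $y$ is finitely ramified, and $\rho'$ is admissible.

Finally, $Y_n$ has infinitely many points with $t_n\in k$, all of degree at most $d$. At their images $x\in Y$ we have $[G':G'_x]\geq[F_n:F_0]/d$. As $n$ is arbitrary, $\rho'$ is not uniform.
\end{proof}

\subsection{Uniformity in deformation families}

\begin{proof}[Proof of corollary \ref{cor:lifts}]
Let $r^u:\pi_1(X_{\kb})\to\SL_2(R^u)$ be the universal deformation of $\bar\rho|_{\pi_1(X_{\kb})}$ with trivial determinant \cite{Maz}. The group $H^2(\pi_1(X_{\kb}),\mathfrak{sl}_2(\Fl))$ vanishes, by freeness or by Poincar\'e duality, so $R^u$ is a power series ring over $\Zl$. Let $\Delta_i$ be the kernel of reduction modulo $\m^i$ in $\Delta=\SL_2(R^u)$. Since $\mathfrak{sl}_2(\Fl)$ is perfect, $[\Delta_i,\Delta_i]=\Delta_{2i}$. In particular $\Delta$ is Lie perfect.

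As in \cite{Bos}, this also shows that $r^u$ is surjective as soon as it is surjective modulo $\m^2$. If it were not, then by irreducibility of $\mathfrak{sl}_2(\Fl)$ there would be a quotient of $R^u$, equal to $\mathbb{Z}/\ell^2\mathbb{Z}$ or $\Fl[\varepsilon]$, over which the image maps isomorphically to $\SL_2(\Fl)$. The first case is excluded by \cite[IV-23, Lemma 3]{Ser}. In the second the deformation would be trivial, because $H^1(\SL_2(\Fl),\mathfrak{sl}_2(\Fl))=0$ for $\ell\geq7$, and this contradicts universality.

The conjugate of $r^u$ by an element of $\pi_1(X)$ is isomorphic to a deformation, so it factors through $r^u$. Hence $\pi_1(X)$ acts on $\Delta$ by conjugation. Together with the cyclotomic character this gives
\[
\rho:\pi_1(X)\to\Aut(\Delta)\times\Zl^\times.
\]
Its image $G$ is virtually pro-$\ell$, and $\Gamma=\Delta/\{\pm1\}$ is a closed subgroup of $\GL_3(R^u)$.

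An automorphism of $\Delta$ which is trivial on $\Delta_1$ is trivial, since $\Delta$ is perfect and $\Delta_1$ has centralizer $\{\pm1\}$. Moreover $\Delta_1$ is a quotient of the geometric pro-$\ell$ fundamental group of the cover trivializing $\bar\rho$. The Galois action on that group defined by a closed point is finitely ramified \cite[Expos\'e XIII]{SGA1}. So $\rho$ is admissible, and theorem \ref{thm:linear} gives a finite set $Z$ and a constant $B_0$ with $[G:G_x]\leq B_0$ for all $x\notin Z$ of degree at most $d$.

Now let $k'$, $r$ and $x$ be as in the statement. The elements of $\Gal(\kb/k(x))$ that map into $\Gamma$ fix $k_\infty$. Those that also fix $k'$ form a group $\Theta$, whose image has index at most $B_0[k':k_\infty]$ in $\Gamma$.

Let $\theta\in\Theta$ and $\gamma\in\pi_1(X_{\kb})$ have the same image under $\rho$. Then $\theta\gamma^{-1}$ acts trivially on $\Delta$, hence on its quotient $r(\pi_1(X_{\kb}))$. By Schur's lemma $r(\theta)=\pm r(\gamma)$. As $r(\pi_1(X_{\kb}))$ contains $-1$, it contains $r(\Theta)$, with index at most $2B_0[k':k_\infty]$.
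\end{proof}

\end{document}
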